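\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\title{A blown-up weighted projective plane without negative curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{MainTh}{Main Theorem}
\newtheorem*{Ques}{Question}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Note}[Th]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}

\begin{abstract}
We show that, in characteristic zero, the blowup of the weighted projective plane $\PP(122^2,3671^2,223871^2)$ at a general point contains no negative curve. More strongly, every curve other than the exceptional one has positive self-intersection, and the cone of curves is not closed. Toric surfaces of Picard number one with this property were known, but none of them is a weighted projective plane. We construct a curve of self-intersection zero on the same surface in characteristic $447743$, and prove by a $p$-adic argument near this curve that no multiple of its class is effective in characteristic zero.
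\end{abstract}

\maketitle

\section*{Introduction}

Let $a,b,c$ be pairwise coprime positive integers and let $\Bbbk$ be a field. The symbolic powers of the ideal of the monomial curve $(t^a,t^b,t^c)$ are governed by the following surface, studied by Cutkosky \cite{C}.

\begin{Def}[\cite{C}, \cite{KM}]
Grade $\Bbbk[x_1,x_2,x_3]$ by the weights $a,b,c$, and let $\fp$ be the prime ideal of the curve $(t^a,t^b,t^c)$.
\begin{enumerate}
\item $X(a,b,c)$ is the blowup of $\PP(a,b,c)$ at the point $(1:1:1)$ defined by $\fp$. We write $E$ for the exceptional curve and $H$ for the pullback of the class of $\cO(1)$.
\item A \emph{negative curve} is an integral curve $C\neq E$ on $X(a,b,c)$ with $C^2<0$.
\end{enumerate}
\end{Def}

The class group of $X(a,b,c)$ is $\Z H\oplus\Z E$, with $H^2=1/abc$, $H\cdot E=0$ and $E^2=-1$. For $r\geq0$ we have
\begin{equation}\label{symbolic}
H^0\bigl(X(a,b,c),\cO(dH-rE)\bigr)=[\fp^{(r)}]_d,
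\end{equation}
where $\fp^{(r)}$ is the $r$-th symbolic power (\cite{KM}, Section 3). So a negative curve exists if and only if some $\fp^{(r)}$ contains a non-zero form of degree less than $r\sqrt{abc}$. There is none for $(1,1,1)$, where the lines through the point have self-intersection zero.

\begin{Ques}[cf.\ \cite{KM}, condition (C1); \cite{CK}; \cite{K}]
Does $X(a,b,c)$ contain a negative curve for every $(a,b,c)\neq(1,1,1)$?
\end{Ques}

The answer is yes when $(a+b+c)^2>abc$ (\cite{C}, \cite{KM}). The monomial curves with non-Noetherian symbolic Rees algebras found in \cite{GNW} also have negative curves. On the other hand, surfaces such as $X(9,10,13)$ are conjectured to have none (see \cite{KM} and the introduction of \cite{GGK}). As far as we know, this has not been proved for any triple. We answer the question in the negative, and we exclude curves of self-intersection zero as well.

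\begin{MainTh}
Let $\Bbbk$ have characteristic zero, and let
\[
(a,b,c)=(122^2,\ 3671^2,\ 223871^2).
\]
For every $r>0$, each non-zero form in $\fp^{(r)}$ has degree greater than $r\sqrt{abc}$. Hence every integral curve $C\neq E$ on $X(a,b,c)$ satisfies $C^2>0$.
\end{MainTh}

The closest earlier result is due to Gonz\'alez-Anaya, Gonz\'alez and Karu \cite{GGK}. They proved the analogous statement for a family of toric surfaces of Picard number one, none of which is a weighted projective plane. We follow their general plan, which is to find a curve of self-intersection zero in positive characteristic and to show that no multiple of its class lifts. In their examples the special fiber contains two disjoint curves, and these generate the whole section ring. We have only one curve, so we need a lifting argument that does not require the section ring to be known.

The question is related to Nagata's conjecture (\cite{CK}, Proposition 5.2). The recent proof of that conjecture \cite{O} and the irrational Seshadri constants of \cite{LU} concern very general configurations. They do not cover $X(a,b,c)$, which has no moduli because the torus acts transitively on general points. In our example $abc$ is a square, so the Seshadri constant is rational. The case where $abc$ is not a square, including $(9,10,13)$, is not settled here.

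The proof has three steps. First we construct a curve $C$ with $C^2=0$ in characteristic $p=447743$. It is the image of $u^p=\varphi(z)$, where $\varphi$ is a polynomial with only three branch points. (Frobenius is used to produce special curves on rational surfaces also in \cite{CvD}.) Next we use the vector field $\partial/\partial u$, which is tangent to $C$, to find two obstructions. The equation of $C$ does not lift modulo $p^2$, and a trivialization of a power of its normal sheaf does not extend far from $C$. Finally we take the $p$-adic logarithm of a hypothetical section in characteristic zero, and show that it would force a relation between these obstructions which cannot hold. The idea of working with the first non-vanishing obstruction along a curve of self-intersection zero comes from Ueda \cite{U}; see Totaro \cite{T} and Kurano \cite{K} for such curves over finite fields.

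Section 1 contains the last step, in the form of a criterion for any blown-up toric surface. In Section 2 we construct $C$, verify the criterion for all triples satisfying certain numerical conditions, and deduce the main theorem.

\section{Lifting multiples of a curve to characteristic zero}

\begin{Note}\label{general}
Let $p\geq7$ be a prime and $A:=\Z_{(p)}$.
\begin{enumerate}
\item Take the toric scheme over $A$ given by a complete fan in $\mathbb{R}^2$, with torus $\operatorname{Spec}A[x^{\pm1},y^{\pm1}]$. Let $\cY$ be its blowup along the section $x=y=1$, with exceptional divisor $E$. The scheme $\cY$ is normal and projective over $A$. Its function field is $K:=\Q(x,y)$. We write $Y$ for its fiber over $\F_p$.
\item A \emph{boundary divisor} is an integral combination $W$ of $E$ and the toric divisors. We use the same letter on $\cY$ and on $Y$, and regard $\cO(W):=\cO_{\cY}(W)$ as a subsheaf of $K$. We have $\cO(W)/p\,\cO(W)=\cO_Y(W)$. Indeed $\cO(W)$ is invertible near $E$, and elsewhere it comes from a module with a basis of monomials.
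\item Let $C\subset Y$ be a geometrically integral curve which is neither $E$ nor a toric divisor. Let $f\in\F_p[x^{\pm1},y^{\pm1}]$ be its equation, so that $C=L+\operatorname{div}(f)$ for a boundary divisor $L$.
\item For a boundary divisor $W$, put
\[
N(W):=\cO_Y(W)/f\,\cO_Y(W-L)=\cO_Y(W)/\cO_Y(W-C).
\]
Restriction of functions identifies $N(W)$ with a subsheaf of the function field $\F_p(C)$.
\item Fix affine open sets $U_1,U_2\subset\cY$ which together cover $C$. Both of them meet $C$.
\end{enumerate}
\end{Note}

Let $U\subset\cY$ be an affine open set meeting $C$. Then $f$ has a lift $f_U\in\cO(L)(U)$. The restriction map $\cO(W)(U)\to N(W)(U)$, $g\mapsto g|_C$, is surjective with kernel
\begin{equation}\label{kernel}
p\,\cO(W)(U)+f_U\,\cO(W-L)(U).
\end{equation}

We measure closeness to $C$ by a valuation which gives weights to both $p$ and $f$.

\begin{Def}
Let $(R,\fm)$ be the local ring of $\cY$ at the generic point of $C$. It is regular, with parameters $p$ and $\tilde f$, where $\tilde f\in R$ is any lift of $f$. For a rational number $\lambda$ with $\frac23<\lambda<\frac34$, let $v=v_\lambda$ be the monomial valuation of $K$ with
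\[
v(p)=1,\qquad v(\tilde f)=\lambda .
\]
Thus $\{g\in R\mid v(g)\geq\mu\}$ is the ideal generated by the $p^i\tilde f^j$ with $i,j\geq0$ and $i+\lambda j\geq\mu$. We write $\ini(g)$ for the initial form of $g\neq0$, and $\widehat K$ for the completion of $K$.
\end{Def}

The valuation $v$ is discrete. The associated graded ring of $R$ is the polynomial ring $\F_p(C)[\Pi,F]$, where $\Pi:=\ini(p)$ and $F:=\ini(\tilde f)$. Since $\lambda<1$, neither $v$ nor $F$ depends on the lift $\tilde f$.

We use the usual properties of the $p$-adic logarithm on $\widehat K$. The series $\log(1+\eta)$ converges for $v(\eta)>0$ and takes products to sums. If $v(\eta)>\frac1{p-1}$, then $\log(1+\eta)$ and $\eta$ have the same initial form. This applies whenever $v(\eta)\geq\frac14$.

\begin{Lem}\label{expansion}
Let $U$ be an affine open set meeting $C$, and put
\[
\cA_U(W):=\sum_{i,j\in\Z}p^if_U^j\,\cO(W-jL)(U)\subset K .
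\]
Every non-zero $g\in\cA_U(W)$ is a finite sum $\sum p^if_U^jg_{ij}$ with $g_{ij}\in\cO(W-jL)(U)$ and $i+\lambda j\geq v(g)$ in each term. In particular
\[
\ini(g)\in\bigoplus_{i,j}N(W-jL)(U)\,\Pi^iF^j .
\]
If $g\in\cO(W)(U)$, we may take $i,j\geq0$ in each term.
\end{Lem}

\begin{proof}
Take any expression $g=\sum p^if_U^jg_{ij}$, and let $\mu$ be the least weight $i+\lambda j$ occurring in it. Then $\mu\leq v(g)$. If $\mu<v(g)$, then $g_{ij}|_C=0$ for every term of weight $\mu$. By \eqref{kernel}, such a term can be replaced by terms with indices $(i+1,j)$ and $(i,j+1)$. The weights form a discrete set, so after finitely many steps we reach $\mu=v(g)$. For the last assertion, start from the expression with the single index $(0,0)$.
\end{proof}

\begin{Th}\label{criterion}
Assume the following.
\begin{enumerate}
\item[(a)] The graded ring $\bigoplus_{j\in\Z}H^0(C,N(jL))$ is $\F_p[T^{\pm1}]$, where $T$ has degree $\nu\geq4$ and $e:=\ord_p(\nu)\leq2$.
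\item[(b)] For all lifts $f_l\in\cO(L)(U_l)$ of $f$ $(l=1,2)$, we have $f_1-f_2\notin p\,\fm$.
\item[(c)] For all $\lambda$ and all lifts $\tau_l\in\cO(\nu L)(U_l)$ of $T$, we have $v_\lambda(\tau_1-\tau_2)\leq e$.
\end{enumerate}
Then $H^0(\cY,\cO(nL))=0$ for every $n>0$.
\end{Th}

\begin{proof}
Suppose that $0\neq G\in H^0(\cY,\cO(nL))$. Then $G\in R$, and $v_\lambda(G)$ is at most the $\fm$-adic order of $G$. So the monomials $\Pi^iF^j$ which can occur in $\ini(G)$ lie in a finite set independent of $\lambda$. We choose $\lambda$ so that they have distinct weights. Then $\ini(G)$ consists of a single term.

Fix lifts $f_1,f_2$ as in (b). Let $\widehat\cA_l$ be the closure of $\cA_{U_l}(0)$ in $\widehat K$, which is a $\Q$-algebra. By Lemma \ref{expansion}, the initial forms of its elements lie in
\[
\Gamma_l:=\bigoplus_{i,j\in\Z}N(-jL)(U_l)\,\Pi^iF^j .
\]
By (a) we have $\Gamma_1\cap\Gamma_2=\F_p[\Pi^{\pm1},S^{\pm1}]$, where $S:=TF^{-\nu}$.

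Call a term $g\Pi^iF^j$ with $g\in\F_p(C)$ \emph{obstructed} if it does not lie in $\Gamma_1+\Gamma_2$. This property is preserved under multiplication by $\F_p^\times$, $\Pi^{\pm1}$ and $S^{\pm1}$. Since $\Gamma_1+\Gamma_2$ is bigraded, a non-empty sum of obstructed terms with distinct degrees in $F$ does not lie in $\Gamma_1+\Gamma_2$.

\smallskip
\emph{Step 1: the first obstruction.}
Put $g:=\frac{f_1-f_2}{p}\big|_C$. Suppose that $g=g_1|_C-g_2|_C$ with $g_l\in\cO(L)(U_l)$. Then the lifts $f_l-pg_l$ contradict (b). Hence $g\Pi F^{-1}$ is obstructed. It has weight $1-\lambda>\frac14$, so it is the initial form of
\[
\Theta:=\log(f_1/f_2).
\]

\smallskip
\emph{Step 2: the second obstruction.}
By (c) we can choose the lifts $\tau_1,\tau_2$ so that $v(\tau_1-\tau_2)$ is maximal. This value is positive and at most $2$. The positive weights $i+\lambda j\leq2$ with $i,j\geq0$ are $\lambda,1,2\lambda,1+\lambda,2$, and they are distinct. Hence
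\[
\ini(\tau_1-\tau_2)=h\,\Pi^{i_0}F^{j_0},\qquad i_0\geq0,\quad 0\leq j_0\leq2 .
\]
Suppose that $h=h_1|_C-h_2|_C$ with $h_l\in\cO((\nu-j_0)L)(U_l)$. Then the lifts $\tau_l-p^{i_0}f_l^{j_0}h_l$ contradict maximality. Therefore
\[
\Lambda:=\log(\tau_1/\tau_2)
\]
has the obstructed initial form $T^{-1}h\,\Pi^{i_0}F^{j_0}$.

Put $t_l:=\tau_l/f_l^\nu\in\widehat\cA_l$, so that $\ini(t_l)=S$. If $\tau_l'\in\cO(-\nu L)(U_l)$ lifts $T^{-1}$, then $t_l\cdot\tau_l'f_l^\nu-1$ has positive valuation. So $t_l$ is a unit of $\widehat\cA_l$. We have $\log(t_1/t_2)=\Lambda-\nu\Theta$ and $v(\Lambda)\leq e<v(\nu\Theta)$. It follows that
\[
\ini(t_1^q-t_2^q)=\ini(q)\,S^q\,\ini(\Lambda)\qquad(q\in\Z,\ q\neq0).
\]

Thus the elements
\begin{equation}\label{list}
\Theta,\qquad\Lambda,\qquad t_1^q-t_2^q\quad(q\neq0)
\end{equation}
all have obstructed initial forms. The degrees of these forms in $F$ are $-1$, $j_0$ and $j_0-q\nu$, which are distinct because $\nu\geq4$. Consequently a non-trivial finite $\Q$-linear combination of the elements \eqref{list} has valuation equal to the least valuation of its terms, and its initial form does not lie in $\Gamma_1+\Gamma_2$.

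\smallskip
\emph{Step 3: the logarithm of $G$.}
The elements $G/f_l^n\in\widehat\cA_l$ have the same initial form, which is a single term of $\Gamma_1\cap\Gamma_2$. After multiplying $G$ by a non-zero rational number, we may assume that this form is $S^d$ for some $d\in\Z$. Put
\[
Z_l:=\log\frac{G}{f_l^n\,t_l^d}\in\widehat\cA_l .
\]
Then $Z_1-Z_2=(d\nu-n)\Theta-d\Lambda$. This combination is non-trivial since $n>0$.

For a Laurent polynomial $\Psi$ over $\Q$, put $Z_l':=Z_l-\Psi(t_l)\in\widehat\cA_l$. By Step 2,
\[
v(Z_1'-Z_2')\leq v(Z_1-Z_2)<\infty,\qquad \ini(Z_1'-Z_2')\notin\Gamma_1+\Gamma_2 .
\]
The first relation allows us to choose $\Psi$ so that $\mu:=\min\{v(Z_1'),v(Z_2')\}$ is maximal. The second then forces $v(Z_1'-Z_2')>\mu$. Hence $Z_1'$ and $Z_2'$ have the same initial form, which lies in $\F_p[\Pi^{\pm1},S^{\pm1}]$. We can cancel it by adding to $\Psi$ a Laurent polynomial over $\Q$. This increases $\mu$, a contradiction.
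\end{proof}

\section{The blowup of $\PP(\alpha^2,\beta^2,\gamma^2)$}

We apply Theorem \ref{criterion} to the following triples.

\begin{Def}\label{admissible}
Let $\alpha,\beta,\gamma$ be pairwise coprime positive integers, and put
\[
m:=\alpha\beta,\qquad k:=m-2\gamma,\qquad p:=2\gamma+1 .
\]
The triple $(\alpha,\beta,\gamma)$ is \emph{admissible} if $p$ is prime, $k\geq2$, and there are integers $s_1,s_2$ with $s_1\beta^2-s_2\alpha^2=\gamma^2$ and $\rho:=\alpha^2-2s_1>0$ such that the numbers
\[
\xi:=\frac{\rho\beta^2}{\gamma}-k,\qquad\kappa:=p-k-\frac{ks_1}{\rho}
\]
satisfy
\begin{equation}\label{ineq}
\frac{k+\xi}{\gamma}<\xi<\frac12,\qquad\kappa\cdot\min\{\xi,\,1-2\xi\}>\frac{mk}{\gamma}.
\end{equation}
\end{Def}

From now on we fix an admissible triple. The inequalities \eqref{ineq} give $\xi>0$, $2k<\gamma$ and $\kappa>mk/\gamma>k$. In particular $\gamma\geq5$, $p\geq11$ and $p<m=p+k-1<2p$.

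\begin{Note}
\begin{enumerate}
\item Put
\[
n_0:=(-1,2),\qquad n_1:=(s_1,\rho),\qquad n_2:=(-s_2,\,2s_2-\beta^2).
\]
Their pairwise determinants are $\alpha^2,\beta^2,\gamma^2$ up to sign, so they are primitive and generate $\Z^2$. They satisfy $\gamma^2n_0+\beta^2n_1+\alpha^2n_2=0$. Hence they span the fan of $\PP(\alpha^2,\beta^2,\gamma^2)$.
\item Let $\cY$ and $Y$ be as in Notation \ref{general} for this fan and the prime $p$. The toric divisors are $D_0\sim\gamma^2H$, $D_1\sim\beta^2H$ and $D_2\sim\alpha^2H$. Put
\[
L:=\gamma\beta^2D_2-mE\sim m(\alpha\beta\gamma H-E),\qquad M:=\beta^2D_2-2E .
\]
On $Y$ we have
\[
L^2=0,\qquad L\cdot D_0=\gamma,\qquad L\cdot E=m,\qquad L\cdot M=\frac{mk}{\gamma}.
\]
\item Let $\sigma$ be the cone spanned by $n_1$ and $n_2$, and let $o\in Y$ be the corresponding torus-fixed point. Put
\[
V=(V_1,V_2):=\frac{\beta^2}{\gamma}(-\rho,s_1).
\]
Then $V_1=-(k+\xi)$, $\langle n_0,V\rangle=m^2/\gamma$, $\langle n_1,V\rangle=0$ and $\langle n_2,V\rangle=-\gamma\beta^2$. So near $o$ the sheaf $\cO(jL+iM)$ is generated by the monomials with exponents in $(j+\frac i\gamma)V+\sigma^\vee$.
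\end{enumerate}
\end{Note}

\begin{Lem}\label{cone}
\begin{enumerate}
\item The monomials $1,x,y,y^2,xy,x^2y$ have order at least $0$ along $D_1$ and at least $-\beta^2$ along $D_2$.
\item The vectors $(1,0)$, $(0,-1)$, $n_+:=(p-k,k)$ and $n_-:=(-\gamma-k,-p)$ lie in the interior of $\sigma$.
\end{enumerate}
\end{Lem}

\begin{proof}
From $\langle n_0,V\rangle=m^2/\gamma$ we get
\begin{equation}\label{V2}
2(V_2-\gamma)=\frac{m(\gamma+k)}{\gamma}-\xi>0 .
\end{equation}

(1) We have $4s_2\alpha^2=4\gamma(V_2-\gamma)=m(m+k)-2\gamma\xi$, which lies strictly between $m^2$ and $2m^2$. Hence $\beta^2/4<s_2<\beta^2/2$, and so $s_1>0$. The assertion follows by pairing the six exponents with $n_1$ and $n_2$.

(2) The cone $\sigma^\vee$ is spanned by $-V$ and $P-V$, where $P:=(2\gamma,\gamma)$. So for each vector $n$ we need $\langle n,V\rangle<\min\{0,\langle n,P\rangle\}$. This is clear for $(1,0)$, and follows from \eqref{V2} for $(0,-1)$. The definition of $\kappa$ says that
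\begin{equation}\label{nplus}
n_+=\frac k\rho\,n_1+\kappa\,(1,0).
\end{equation}
Hence $\langle n_+,V\rangle=\kappa V_1<0<\langle n_+,P\rangle$. Finally $\langle n_-,P\rangle<0$, and \eqref{V2} gives
\[
\langle n_-,V-P\rangle=\xi\Bigl(m+\frac12\Bigr)-\frac m2-\frac{mk}{2\gamma},
\]
which is negative since $\xi<\frac12$.
\end{proof}

By Lemma \ref{cone} (1), the module
\[
B:=A\cdot(y-1)^2+A\cdot y(x-1)^2
\]
is contained in $H^0(\cY,\cO(M))$.

\subsection{A curve of self-intersection zero}

Put
\[
\varphi(z):=\frac{3\cdot5\cdots(2k-1)}{2\cdot4\cdots(2k-2)}\int_0^z(1-\zeta^2)^{k-1}\,d\zeta .
\]
Since $2k-1<p$, we have $\varphi\in A[z]$. Its reduction modulo $p$ is an odd polynomial of degree $2k-1$, and $\varphi\mp1$ vanishes to order exactly $k$ at $z=\pm1$.

We introduce variables $u,z$ by
\begin{equation}\label{xy}
x=\frac{u^2(z^2-1)}{2(uz-1)},\qquad y=\frac{(uz-1)^2}{u^2-1}.
\end{equation}
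With $\Delta:=(uz-1)^2-(u^2-1)$, we have
\begin{equation}\label{xy1}
x-1=\frac{\Delta}{2(uz-1)},\qquad y-1=\frac{\Delta}{u^2-1}.
\end{equation}
It follows that
\begin{equation}\label{inverse}
uz-1=2y\,\frac{x-1}{y-1},\qquad u^2-1=4y\Bigl(\frac{x-1}{y-1}\Bigr)^2 .
\end{equation}
So, both over $\Q$ and over $\F_p$, the functions $x,y$ generate the fixed field of the involution $(u,z)\mapsto(-u,-z)$.

\begin{Def}
Let $\psi:\PP^1\to Y$ be the morphism obtained by substituting $u=\varphi(w)$ and $z=w^p$ in \eqref{xy}. Let $C$ be its image.
\end{Def}

\begin{Prop}\label{curve}
\begin{enumerate}
\item $C\sim L$. In particular $C^2=0$, and $C$ is nef.
\item $C$ passes through $o$, and meets $D_1\cup D_2$ nowhere else.
\item The function field of $C$ is $\F_p(w^2)$. Its place $Q$ given by $w^2=1$ lies over $o$, and $(\ord_Qx,\ord_Qy)=n_+$.
\end{enumerate}
\end{Prop}

\begin{proof}
We count points over $\overline{\F}_p$. At $w=\pm1$ the functions $u^2-1$, $z^2-1$ and $uz-1$ have orders $k$, $p$ and $k$. At every other finite point we have $z\neq\pm1$. So the points at which $x$ or $y$ is not a unit are the following.
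\[
\begin{array}{l|l}
\text{point}&(\ord x,\ \ord y)\\ \hline
w=\pm1&n_+\\
w=\infty&2n_-\\
u=0&\text{a positive multiple of }(1,0)\\
u=\pm1,\ w\neq\pm1&\text{a positive multiple of }(0,-1)\\
uz=1,\ w\neq\pm1&\ord(uz-1)\cdot n_0
\end{array}
\]
By Lemma \ref{cone} (2), the points in the first four rows map to $o$. Those in the last row map to the open orbit of $D_0$. This proves (2). It also shows that $D_0$ is Cartier near $C$, and that
\[
\deg\psi^*D_0=(p+2k-1)-2k=2\gamma .
\]

The polynomial $\Delta(\varphi(w),w^p)$ has degree $2(p+2k-1)$ and order $k$ at $w=\pm1$. It does not vanish at the points in the last three rows. Hence \eqref{xy1} gives
\[
\deg\psi^*E=2(p+2k-1)-2k=2m .
\]

The degree of $\PP^1\to C$ divides both $2\gamma$ and $2m$. It is even because $x$ and $y$ are even functions of $w$. Since $\gcd(\gamma,m)=1$, it equals $2$. This proves (3). Moreover $C\cdot D_0=\gamma$ and $C\cdot E=m$. These two numbers determine a class in $\Z H\oplus\Z E$, so $C\sim L$.
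\end{proof}

We are now in the situation of Notation \ref{general}. We choose $f$ with $C=L+\operatorname{div}(f)$, and number the affine open sets so that $o\in U_1$.

\subsection{Sections on the curve}

We first verify condition (a) of Theorem \ref{criterion}.

\begin{Prop}\label{conda}
We have $\bigoplus_{j\in\Z}H^0(C,N(jL))=\F_p[T^{\pm1}]$. The degree $\nu>0$ of $T$ is divisible by $\gamma$ and not by $p^3$.
\end{Prop}

\begin{proof}
We begin by bounding the arithmetic genus of $C$. Since $H^1(Y,\cO_Y)=0$, Serre duality gives $p_a(C)\leq h^0(K_Y+C)$. We have $K_Y=E-D_0-D_1-D_2$, so $(K_Y+C-E)\cdot C<0$. As $C$ is nef, $K_Y+C-E$ has no non-zero section. Restricting to $E$, we obtain
\[
p_a(C)\leq h^0(\PP^1,\cO(m-1))=m .
\]

The conductor of a curve singularity has colength at most twice the delta invariant in the normalization (\cite{S}, Chapter IV, no.\ 11). So, over $\overline{\F}_p$, the conductor of $C$ defines a subscheme $\Sigma$ of the normalization $\PP^1$ of length at most $2m\leq p^2$. The group of line bundles of degree zero on $C$ is a quotient of $\cO_\Sigma^\times$. The $p^2$-th power of an element of $\cO_\Sigma^\times$ is locally constant, and hence has finite order prime to $p$.

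Since $\gamma V\in\Z^2$, Proposition \ref{curve} shows that $N(\gamma L)$ is a line bundle of degree zero. Therefore $N(nL)$ is trivial for some positive multiple $n$ of $\gamma$ with $p^3\nmid n$. It is then trivial over $\F_p$ as well.

Let $0\neq s\in H^0(C,N(jL))$. Then $s^n$ generates the trivial bundle $N(njL)$, so $s^{-1}=s^{n-1}s^{-n}$ lies in $H^0(C,N(-jL))$. Thus every non-zero homogeneous element of our ring is a unit. The part of degree zero is $\F_p$, so the ring is $\F_p[T^{\pm1}]$ with $\nu\mid n$.

Near $o$, the sections $T$ and $T^{-1}$ lift to sections whose product is a unit. Hence there is a lattice point $b\in\nu V+\sigma^\vee$ with $-b\in-\nu V+\sigma^\vee$. This forces $b=\nu V$. Since $(-\rho,s_1)$ is primitive and $\gcd(\beta,\gamma)=1$, we conclude that $\gamma\mid\nu$.
\end{proof}

The next lemma is the reason for the second inequality in \eqref{ineq}.

\begin{Lem}\label{vanishing}
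\begin{enumerate}
\item $H^0(C,N(M+jL))=0$ for $j=1,-1,-2$.
\item Every element of $H^0(C,N(M))$ is the restriction of an element of $B$. The same holds for $H^0(Y,\cO_Y(M))$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $V^{(j)}:=(j+\frac1\gamma)V$, and let $s\in\F_p(C)$ be a non-zero global section of $N(M+jL)$. For sufficiently divisible $n$, the power $s^n$ is a section of a line bundle of degree $nmk/\gamma$ on $C$. This bundle is generated at $o$ by the monomial with exponent $nV^{(j)}$. Hence
\begin{equation}\label{upper}
\ord_Q(s)-\langle n_+,V^{(j)}\rangle\leq\frac{mk}{\gamma}.
\end{equation}

On the other hand, $s$ is the restriction of a quotient $g/\eta$ of Laurent polynomials. Here $\eta$ has exponents in $\sigma^\vee$ and constant term $1$, and $g$ has exponents in $V^{(j)}+\sigma^\vee$. For an exponent $b=(b_1,b_2)$ of $g$, formula \eqref{nplus} gives
\begin{equation}\label{lower}
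\langle n_+,b-V^{(j)}\rangle=\frac k\rho\langle n_1,b\rangle+\kappa\Bigl(b_1+\bigl(j+\tfrac1\gamma\bigr)(k+\xi)\Bigr).
\end{equation}
Both summands are non-negative, because $n_1$ and $(1,0)$ lie in $\sigma$.

(1) Put $\xi':=(k+\xi)/\gamma$, so that $0<\xi'<\xi<\frac12$. For $j=1,-1,-2$, the fractional part of $(j+\frac1\gamma)(k+\xi)$ is respectively
\[
\xi+\xi',\qquad 1-\xi+\xi',\qquad 1-2\xi+\xi' .
\]
Each of these exceeds $\min\{\xi,1-2\xi\}$. By \eqref{ineq}, the quantity \eqref{lower} exceeds $mk/\gamma$ for every $b$. This contradicts \eqref{upper}.

(2) Let $j=0$. Each monomial of $g$ either has $b_1\geq1$ or is $y^i$ with $i\geq0$. Every non-constant monomial of $\eta$ has positive degree in $x$. Setting $x=0$ in the generators of $B$ gives $(y-1)^2$ and $y$. So, after subtracting from $s$ the restriction of an element of $B$, we may assume that $1$ and $y$ do not occur in $g$.

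For $b_1\geq1$, the quantity \eqref{lower} is at least $\kappa>mk/\gamma$. For $y^i$ with $i\geq2$, it is at least
\[
2k+\frac{\kappa(k+\xi)}{\gamma}>2k+\frac{k^2}{\gamma}=\frac{mk}{\gamma}.
\]
By \eqref{upper}, the modified section is zero. Finally $M-L$ is not effective, since its coefficient of $H$ is negative. Hence $H^0(Y,\cO_Y(M))$ injects into $H^0(C,N(M))$.
\end{proof}

\subsection{A vector field tangent to the curve}

Consider the derivation
\[
\delta:=\tfrac12(y-1)^2\,u(u^2-1)\frac{\partial}{\partial u}
\]
of $\Q(u,z)$. Differentiating \eqref{xy} and using \eqref{inverse}, we find that $\delta x=g_1x$ and $\delta y=g_2y$, where
\begin{align*}
g_1&=(x-1)(2xy-3y+1)=2x^2y-5xy+3y+x-1,\\
g_2&=(y-1)(2x-y-1)=2xy-y^2-2x+1 .
\end{align*}
So $\delta$ preserves $A[x^{\pm1},y^{\pm1}]$. Put $\ell:=2x-y-1$.

\begin{Lem}\label{connection}
Let $\chi\in my\ell+B$ and $j\in\Z$. Then $g\mapsto\delta g-j\chi g$ maps the sheaf $\cO(jL)$ into $\cO(jL+M)$.
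\end{Lem}

\begin{proof}
Since $\cY$ is normal, it suffices to compare orders along prime divisors. The assertion is clear along those meeting the torus. Along $D_1$ and $D_2$ it follows from Lemma \ref{cone} (1), because $x\,\partial/\partial x$ and $y\,\partial/\partial y$ do not lower the order along a toric divisor.

The only monomial of $g_1$, $g_2$ or $\chi$ with negative order along $D_0$ is $x$. Its order is $-1$, and it does not occur in $\chi$. Its coefficient in
\[
\frac{\delta(x^{b_1}y^{b_2})}{x^{b_1}y^{b_2}}=b_1g_1+b_2g_2
\]
is $b_1-2b_2=-\langle n_0,b\rangle$, which vanishes for monomials of order zero. Hence $\delta$ preserves the local ring of $D_0$.

It remains to treat $E$. Modulo $(x-1,y-1)^3$ we have $\delta x\equiv\ell\cdot(x-1)$ and $\delta y\equiv\ell\cdot(y-1)$. By Euler's formula,
\[
\ord_E\bigl(\delta g/g-\ord_E(g)\,\ell\bigr)\geq2
\]
for non-zero Laurent polynomials $g$, and hence for all $g\in K^\times$. We also have $\ord_E(\chi-m\ell)\geq2$. If $\ord_E(g)=jm$, these inequalities give $\ord_E(\delta g-j\chi g)\geq jm+2$. If $\ord_E(g)>jm$, the same bound holds since $\ord_E(\ell)=1$.
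\end{proof}

Put $f':=u^p-\varphi(z)$, and let $R'$ be the localization of $A[u,z]$ at the prime ideal $(p,f')$. Its residue field is $\F_p(w)$, via $u=\varphi(w)$ and $z=w^p$, and it dominates $R$. Modulo $p$ we obtain an extension of discrete valuation rings. Both the extension of fraction fields and the extension of residue fields have degree $2$, so the ramification index is $1$. Thus every lift $\tilde f\in R$ of $f$ can be written as
\begin{equation}\label{local}
\tilde f=h\,(f'+pg),\qquad h\in R'^{\times},\quad g\in R' .
\end{equation}

Since $\partial f'/\partial u=pu^{p-1}$, it follows that $f$ divides $\delta f$ in characteristic $p$. By Lemma \ref{connection}, $\delta f/f-my\ell$ is a global section of $\cO_Y(M)$. By Lemma \ref{vanishing} (2), we can therefore fix $\chi\in my\ell+B$ with $\delta f=\chi f$ in characteristic $p$. We put
\[
\nabla_jg:=\delta g-j\chi g .
\]

Note that $\delta$ preserves $R$ and $\fm$. As $v(\delta\tilde f)\geq\lambda$, we also have
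\begin{equation}\label{continuous}
v(\delta g)\geq v(g)\qquad(g\in R).
\end{equation}

We now verify conditions (b) and (c). The first proof divides the derivative of $u^p$ by $p$, a device familiar from \cite{DI}.

\begin{Prop}\label{condb}
For all lifts $f_l\in\cO(L)(U_l)$ of $f$, we have $f_1-f_2\notin p\,\fm$.
\end{Prop}

\begin{proof}
Suppose that $f_1-f_2\in p\,\fm$. By the choice of $\chi$, the function $p^{-1}\nabla_1f_l$ lies in $\cO(L+M)(U_l)$. The difference of these two functions lies in $\fm$. So their restrictions to $C$ glue to a section of $N(L+M)$, which is zero by Lemma \ref{vanishing} (1). Thus $\nabla_1f_1\in p\,\fm$.

Write $f_1=h(f'+pg)$ as in \eqref{local}. Then
\[
\nabla_1f_1=(\nabla_1h)(f'+pg)+p\,h\,\delta(u)\Bigl(u^{p-1}+\frac{\partial g}{\partial u}\Bigr),
\]
and $h\,\delta(u)$ is a unit of $R'$. Reduction modulo $p$ shows that $\nabla_1h\in pR'$. Dividing by $p$, we obtain
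\[
u^{p-1}+\frac{\partial g}{\partial u}\in(p,f')R' .
\]
This ideal is stable under $\partial/\partial u$, and $(\partial/\partial u)^p$ vanishes modulo $p$. Applying $(\partial/\partial u)^{p-1}$ gives $(p-1)!\in(p,f')R'$, which is false.
\end{proof}

\begin{Prop}\label{condc}
Put $e:=\ord_p(\nu)$. For all $\lambda$ and all lifts $\tau_l\in\cO(\nu L)(U_l)$ of $T$, we have $v_\lambda(\tau_1-\tau_2)\leq e$.
\end{Prop}

\begin{proof}
Suppose that $v(\tau_1-\tau_2)>e$. The product of $\tau_l$ with a lift of $T^{-1}$ is a function on $U_l$ which equals $1$ on $C$. Inverting it does not change $U_l\cap C$, so we may assume that $\tau_l^{-1}\in\cO(-\nu L)(U_l)$. Put
\[
\omega_l:=\frac{\nabla_\nu\tau_l}{\tau_l}\in\cO(M)(U_l).
\]
Then $\omega_1-\omega_2=\delta(\tau_1/\tau_2-1)\cdot\tau_2/\tau_1$. By \eqref{continuous}, we have $v(\omega_1-\omega_2)>e$.

We claim that $v(\omega_1-b)>e$ for some $b\in B$. Suppose that $b\in B$ satisfies $v(\omega_1-b)\leq e$. Then $\omega_1-b$ and $\omega_2-b$ have the same initial form. By Lemma \ref{expansion}, its coefficient of $\Pi^iF^j$ lies in $H^0(C,N(M-jL))$. Here $i\geq0$ and $0\leq j\leq2$, because $e\leq2$ and $\lambda>\frac23$. By Lemma \ref{vanishing}, only $j=0$ occurs, and the initial form is that of an element of $B$. Adding this element to $b$ increases $v(\omega_1-b)$. The claim follows after finitely many steps.

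By Lemma \ref{expansion} again,
\begin{equation}\label{omega}
\omega_1\in B+p^{e+1}\cO(M)(U_1)+f_1\,\cO(M-L)(U_1),
\end{equation}
where $f_1\in\cO(L)(U_1)$ is a lift of $f$.

We show that \eqref{omega} fails in the stalk at $o$. Since $(1,0)$ is interior to $\sigma$, every non-constant monomial with exponent in $\sigma^\vee$ has positive degree in $x$. Since $V_1/\gamma>-1$, every monomial of $\cO(M)_o$ has non-negative degree in $x$. So the substitution $x=0$ defines maps $\cO_{\cY,o}\to A$ and $\cO(M)_o\to A[y^{\pm1}]$. Define an $A$-linear map $\varepsilon:\cO(M)_o\to A$ by
\[
\varepsilon(g):=(\text{coefficient of $1$ in }g|_{x=0})-(\text{coefficient of $y^2$ in }g|_{x=0}).
\]

We have $\varepsilon(B)=0$. The monomials of $\cO(L)_o$ have degree at least $-k-\xi$ in $x$, hence at least $-k$. Those of $\cO(M-L)_o$ have degree at least $(1-\frac1\gamma)(k+\xi)>k$. So $\varepsilon$ vanishes on $f_1\cO(M-L)_o$. Thus \eqref{omega} gives $\varepsilon(\omega_1)\in p^{e+1}A$.

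On the other hand, $\tau_1=\eta\,x^{\nu V_1}y^{\nu V_2}$ for a unit $\eta$ of $\cO_{\cY,o}$. Hence
\[
\omega_1=\frac{\delta\eta}{\eta}+\nu\,(V_1g_1+V_2g_2-\chi).
\]
The derivation $\delta$ kills constants and does not lower the degree in $x$, so $\varepsilon(\delta\eta/\eta)=0$. We also have $\varepsilon(g_1)=-1$, $\varepsilon(g_2)=2$ and $\varepsilon(\chi)=m$. Therefore
\[
\varepsilon(\omega_1)=\nu\bigl(\langle n_0,V\rangle-m\bigr)=\frac{\nu\,m\,(\gamma+k)}{\gamma}.
\]
Since $\gamma+k<p<m<2p$, this number has $p$-adic order exactly $e$. This is a contradiction.
\end{proof}

\subsection{Non-existence of negative curves}

It remains to exhibit an admissible triple.

\begin{Lem}\label{example}
The triple $(\alpha,\beta,\gamma)=(122,\,3671,\,223871)$ is admissible.
\end{Lem}

\begin{proof}
Let $g^2+h^2=q^2$ be a primitive Pythagorean triple with $h$ even, and put
\begin{equation}\label{pyth}
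\alpha=2q,\quad\beta=qh+g,\quad\gamma=q\beta-h,\quad s_1=2q^2-1,\quad s_2=\frac{\beta^2+h^2-1}{4}.
\end{equation}
Then $\beta$ and $\gamma$ are odd, $s_2$ is an integer, and $\alpha,\beta,\gamma$ are pairwise coprime. We have
\[
s_1\beta^2-s_2\alpha^2-\gamma^2=q^2-h^2-(\beta-qh)^2=0,
\]
and
\[
k=2h,\qquad\rho=2,\qquad\xi=\frac{2(g\beta+h^2)}{\gamma},\qquad\kappa=2qg-3h+1 .
\]

Our triple comes from $(g,h,q)=(11,60,61)$. In this case
\[
m=447862,\quad k=120,\quad p=447743,\quad\xi=\frac{87962}{223871},\quad\kappa=1163 .
\]
The first condition in \eqref{ineq} is clear. Since $1-2\xi=47947/223871<\xi$, the second reads
\[
1163\cdot47947=55762361>53743440=mk .
\]

Finally $447743$ is prime. This can be checked by trial division up to $669$. Alternatively, $84209^{1061}\equiv1\pmod{447743}$ and $\gcd(84208,447743)=1$. As $1061$ is prime, every prime factor of $447743$ is congruent to $1$ modulo $1061$, and $1061^2>447743$.
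\end{proof}

Together with Lemma \ref{example}, the following theorem gives the main theorem.

\begin{Th}\label{main}
Let $(\alpha,\beta,\gamma)$ be admissible, let $(a,b,c)=(\alpha^2,\beta^2,\gamma^2)$, and let $\Bbbk$ have characteristic zero. Then $[\fp^{(r)}]_d=0$ whenever $r>0$ and $d\leq r\sqrt{abc}$. Every integral curve on $X(a,b,c)$ other than $E$ has positive self-intersection.
\end{Th}

\begin{proof}
Propositions \ref{conda}, \ref{condb} and \ref{condc} verify the hypotheses of Theorem \ref{criterion}; note that $\nu\geq\gamma\geq5$. Hence $H^0(\cY,\cO(nL))=0$ for all $n>0$. By flat base change, no positive multiple of $\sqrt{abc}\,H-E$ is effective on $X(a,b,c)=\cY\otimes_A\Bbbk$. Some positive multiple of $H$ is effective, so $dH-rE$ is not effective when $r>0$ and $d\leq r\sqrt{abc}$. Now \eqref{symbolic} gives the first assertion.

An integral curve other than $E$ has class $dH-rE$ with $d>0$ and $r\geq0$. Its self-intersection is $d^2/abc-r^2$, which is therefore positive.
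\end{proof}

\begin{Cor}
In the situation of Theorem \ref{main}, the following hold.
\begin{enumerate}
\item The class $D:=\sqrt{abc}\,H-E$ has positive degree on every curve, and $D^2=0$. The cone of curves of $X(a,b,c)$ is not closed. The Seshadri constant of $\cO(1)$ at a general point of $\PP(a,b,c)$ is $1/\sqrt{abc}$, and no curve attains it.
\item The symbolic Rees algebra $\bigoplus_{r\geq0}\fp^{(r)}$ is not finitely generated.
\item Consider the $abc$ points $(\zeta_1:\zeta_2:\zeta_3)\in\PP^2(\mathbb{C})$ with $\zeta_1^a=\zeta_2^b=\zeta_3^c=1$. If a plane curve of degree $d$ has multiplicities $r_i$ at these points, then $\sum r_i<d\sqrt{abc}$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) We have $D\cdot E=1$ and $D\cdot(dH-rE)=d/\sqrt{abc}-r$. So $D$ is positive on every curve by Theorem \ref{main}. Being nef, $D$ lies in the closure of the cone of curves. It does not lie in the cone itself, since $D^2=0$. The assertion on the Seshadri constant restates these properties of $D$.

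(2) By (1), the infimum of $d/r$ over all non-zero spaces $[\fp^{(r)}]_d$ with $r>0$ is $\sqrt{abc}$. If the algebra were finitely generated, one of its homogeneous generators would attain this infimum.

(3) We use the standard passage to the quotient (cf.\ \cite{CK}, \cite{GGK}). Multiply together the translates of the equation of the curve under $\mu_a\times\mu_b\times\mu_c$. The product is a polynomial in the $a$-th, $b$-th and $c$-th powers of the coordinates. It defines a non-zero element of $\fp^{(\sum r_i)}$ of weighted degree $abc\cdot d$. Hence $abc\cdot d>\sqrt{abc}\,\sum r_i$.
\end{proof}

\begin{Rem}
In \eqref{pyth}, let $q\to\infty$ with $\frac18\leq g/q\leq\frac15$. Then $\xi-2g/q\to0$ and $\kappa$ grows like $q^2$, while $mk/\gamma$ grows like $q$. So \eqref{ineq} holds for all such triples with $q$ large, and Theorem \ref{main} applies whenever $2\gamma+1$ is prime. We expect this to happen infinitely often, but we have not proved it.
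\end{Rem}

\end{document}
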